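\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}
\newcommand{\N}{\mathbb N}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\Prob}{\mathbb P}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{On biorthogonal distortion in spaces of finite cotype}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a Banach space of finite cotype with a $1$-unconditional basis contains either $\ell_1$ or a subspace with asymptotic biorthogonal systems of arbitrarily small constant. Consequently every space of finite cotype is either saturated with $\ell_1$, or has a subspace which for each $K$ can be renormed to contain no $K$-unconditional basic sequence. Tsirelson's space itself carries such systems and such renormings.
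\end{abstract}

\section{Introduction}

A basic question in the theory of distortion is how much of the geometry of a Banach space can be destroyed, on all of its subspaces at once, by a change of norm. The strongest known answers come from asymptotic biorthogonal systems. These are infinite families of almost orthogonal subsets of the sphere, each of which meets every subspace. They give arbitrary distortion. They also give something for which distortion alone is not known to suffice, namely equivalent norms with no $K$-unconditional basic sequence \cite{GM}. Such systems have been found in specially constructed spaces, and transferred from there to $\ell_p$ and related spaces \cite{OS}. For Tsirelson's space $T$ even arbitrary distortion was left open by Odell and Tomczak-Jaegermann \cite{OT}, who showed that the most natural renormings do not produce it (see also \cite[Section 8]{DLT}).

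We show that in spaces of finite cotype this strongest form of distortion is the rule. Our main result (Theorem~\ref{main}) is that a space of finite cotype with a $1$-unconditional basis contains $\ell_1$ or a biorthogonally distortable subspace. It follows, with no assumption about bases, that a space of finite cotype keeps uniformly unconditional sequences under all renormings of its subspaces only if it is saturated with $\ell_1$ (Corollary~\ref{dich}). To our knowledge this is new even for uniformly convex spaces. For $T$ no passage to a subspace is needed (Theorem~\ref{whole}), which in particular answers the first problem of \cite{OT}.

The proof uses no auxiliary space. To each coordinate of a vector or a functional we attach a random integer, computed from the norms of the restrictions to intervals ending at that coordinate. The computation takes place on a scale so coarse that a functional and a vector produce nearly the same distribution wherever one acts on the other. Sorting coordinates by the value of this integer gives the system. The integer detects a pattern modelled on the rapidly increasing sequences of \cite{S} and \cite{GM}, but it is read upwards from a single coordinate.

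Section~\ref{prelim} fixes the terminology and builds the scale. The main theorem is proved in Section~\ref{sec:main}. Section~\ref{further} treats $T$ and the renormings, and Section~\ref{problems} lists what remains open. For unexplained notation see \cite{LT}, and for $T$ see \cite{CS}.

\section{Preliminaries}\label{prelim}

Spaces are real, and subspaces are infinite dimensional. We write $Y\prec X$ if $Y$ is a block subspace of $X$. If $x$ is a vector or a functional, $Ex$ is its restriction to $E\subseteq\N$ and $|x|$ is its coordinatewise modulus.

Following \cite{GM}, sets $A_n\subseteq S_X$ and $A_n^*\subseteq B_{X^*}$, $n\in\N$, form an \emph{asymptotic biorthogonal system with constant $\delta$} if
\begin{itemize}
\item[i)] each $A_n$ meets every infinite dimensional linear subspace of $X$;
\item[ii)] for each $x\in A_n$ some $f\in A_n^*$ satisfies $f(x)>1-\delta$;
\item[iii)] $|f(x)|<\delta$ whenever $x\in A_n$, $f\in A_k^*$ and $k\ne n$.
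\end{itemize}
$X$ is \emph{biorthogonally distortable} if it has such a system for every $\delta>0$. The norms $\delta\|x\|+\sup_{f\in A_1^*}|f(x)|$ then show that $X$ is arbitrarily distortable. By the Hahn--Banach theorem a system passes from $X$ to any space contained in $X$ up to a finite dimensional subspace. If $X$ has a basis it is enough to check i) for block subspaces, since one may then replace $A_n$ by a small neighbourhood.

James \cite{J} showed that every renorming of $\ell_1$ or $c_0$ contains almost isometric copies of that space. The first arbitrarily distortable space is Schlumprecht's \cite{S}, and asymptotic $\ell_1$ examples are given in \cite{AD}. Odell and Schlumprecht \cite{OS} proved that $\ell_p$, $1<p<\infty$, is biorthogonally distortable. Tomczak-Jaegermann \cite{TJ} proved that a space with no unconditional basic sequence has an arbitrarily distortable subspace. Together with the results of Milman and Tomczak-Jaegermann \cite{MT} and Maurey \cite{M}, this gives an arbitrarily distortable subspace in every space of nontrivial type. These methods do not reach $T$, which contains $\ell_1^n$'s uniformly. For classes of norms which fail to distort $T$ see \cite{OTW} and \cite{OT}.

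Until the end of Section~\ref{sec:main}, $X$ has a $1$-unconditional basis, has cotype $q<\infty$ with constant $C$, and does not contain $\ell_1$. The basis is then shrinking and boundedly complete. The cotype inequality gives
\begin{equation}\label{cotype}
\sum_l|x_l|\le|x|\quad\Longrightarrow\quad\sum_l\|x_l\|^q\le C^q\|x\|^q .
\end{equation}
Fix an integer $B\ge(4C)^q$. By \eqref{cotype}, a sum of $B$ disjointly supported vectors of norm at least $\frac12$ has norm at least $2$.

We shall use a standard diagonal argument. Let $v$ be a bounded function of block subspaces such that $v(Y')\le v(Y)$ whenever a tail of $Y'$ is a block subspace of $Y$. Then every block subspace contains some $Z$ on which $v$ is \emph{stable}, that is, $v(Y)=v(Z)$ for all $Y\prec Z$. Countably many functions can be stabilized in turn, along any countable well-ordering.

Let $\Omega$ be the set of nondecreasing functions $h:\N\to\{0,1,2,\dots\}$ with $h(t)\le t$. It is compact and metrizable under pointwise convergence. Call $\K\subseteq\Omega$ \emph{small} if its closure consists of bounded functions, and \emph{solid} if it contains every $h\in\Omega$ lying below one of its members. A finite set $F\subseteq\N$ has the counting function $n_F(t)=|F\cap[1,t]|$. A family of finite sets is \emph{small} if its counting functions form a small set. Equivalently, no sequence from the family converges pointwise to an infinite set.

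For $L\in\N$ let $\F_L$ consist of all sets $\{t_1<\dots<t_r\}$, $r\ge0$, for which some $u\in B_X\cup B_{X^*}$ satisfies
\[
\|(t_{j-1},t_j]u\|\ge2^{-L}\quad\text{for all } j\le r,\qquad\text{where } t_0=0 .
\]

Let $\K$ be small with $0\in\K$. A finite set $\sigma$ is a \emph{node} for $\K$ if $n_\rho\in\K$ for each proper initial segment $\rho$ of $\sigma$. A node is \emph{inner} if $n_\sigma\in\K$, and \emph{terminal} otherwise. The \emph{children} of an inner node $\sigma$ are the sets $\sigma\cup\{s\}$ with $s>\max\sigma$, where $\max\emptyset=0$. The \emph{label} of a nonempty node is its largest element. There is no infinite branch of nodes, since the counting functions along it would converge to an unbounded function. We may therefore argue by induction on the rank of a node.

A \emph{$\K$-tree} is a finite set of nodes, containing $\emptyset$ and closed under initial segments, in which each inner node has exactly $B$ children and the labels increase strictly in the lexicographic (depth-first) order.

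\begin{prop}\label{small}
{\rm a)} Each $\F_L$ is small.

{\rm b)} The sets of labels of $\K$-trees form a small family.
\end{prop}

\begin{proof}
a) Suppose members of $\F_L$ converge to an infinite set $\{t_1<t_2<\cdots\}$. A coordinatewise cluster point $u$ of the corresponding vectors or functionals has bounded partial sums, and $\|(t_{j-1},t_j]u\|\ge2^{-L}$ for all $j$. This is impossible for a shrinking and boundedly complete basis.

b) For a node $\sigma$, let $\mathcal L_\sigma$ be the family of sets of labels of the proper extensions of $\sigma$ in a $\K$-tree. We show by induction that $\mathcal L_\sigma$ is small. This is trivial for terminal $\sigma$. If $\sigma$ is inner, each member of $\mathcal L_\sigma$ is a union of $B$ sets $\{s\}\cup F$ with $F\in\mathcal L_{\sigma\cup\{s\}}$ and $s<F$. Such sets form a small family: along a subsequence either $s\to\infty$ and the limit is empty, or $s$ is constant and the inductive hypothesis applies.
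\end{proof}

We now define the scale. Let $\K_0=\{h\in\Omega:h\le1\}$. Given $\K_k$, let $\K_{k+1}$ consist of those $h\in\Omega$ which satisfy at least one of the following.
\begin{itemize}
\item[(K1)] $h\le h'+h''+2^{k+1}$ for some $h',h''\in\K_k$.
\item[(K2)] There are $h'\in\K_k$ and sets $F_L\in\F_L$, $L\in\N$, such that $h(t)\le n_{F_L}(t)+L+k$ for all $t$ and $L$ with $h'(t)<L$.
\item[(K3)] $h\le n_F$, where $F$ is the set of labels of a $\K_k$-tree.
\end{itemize}

\begin{prop}\label{scale}
The sets $\K_k$ are increasing, solid and small, and $\K_k$ contains every $h\in\Omega$ with $h\le2^k$.
\end{prop}

\begin{proof}
Only smallness needs proof. Assume $\K_k$ is small. Condition (K1) clearly defines a small set, and so does (K3) by Proposition~\ref{small}. Let $h_r\to h$, where $h_r$ satisfies (K2) with $h_r'$ and $F_{L,r}$. Along a subsequence $h_r'\to h'$, and $\sup h'<L$ for some $L$. Along a further subsequence $F_{L,r}$ converges to a finite set $F$. For each $t$ we eventually have $h_r'(t)<L$, so $h(t)\le|F|+L+k$.
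\end{proof}

The last preliminary step finds a subspace in which certain tree sums are hereditarily as large as they can be. It is a stabilization in the spirit of \cite{MMT} and \cite{OTW}. Let $\Sigma$ be the countable set of pairs $(D,\sigma)$, where $D\in\N$ and $\sigma$ is a node for $\K_D$. We omit $D$ from the notation. Suppose a number $\kappa_\sigma>0$ is given for each inner node. For $\vartheta:\Sigma\to\N$ and $Y\prec X$, define \emph{$(\sigma,\vartheta)$-vectors in $Y$} by induction on rank.
\begin{itemize}
\item If $\sigma$ is terminal, they are the finitely supported $y\in B_Y$ whose support lies beyond $\max\sigma$ and $\vartheta(\sigma)$.
\item If $\sigma$ is inner, they are the vectors $\kappa_\sigma(z_1+\dots+z_B)$, where $z_l$ is a $(\sigma\cup\{s_l\},\vartheta)$-vector in $Y$. Here $s_1$ exceeds $\max\sigma$ and $\vartheta(\sigma)$, and $s_{l+1}$ exceeds all labels and support points used in forming $z_l$.
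\end{itemize}
Thus an $(\emptyset,\vartheta)$-vector is a linear combination of successive vectors of $B_Y$, its \emph{leaves}, indexed by the terminal nodes of a $\K_D$-tree. Put
\[
v_\sigma(Y)=\inf_\vartheta\ \sup\{\|z\|:z\text{ is a $(\sigma,\vartheta)$-vector in }Y\}.
\]

\begin{prop}\label{stable}
There are $Z\prec X$ and numbers $\kappa_\sigma\le\frac12$ such that $v_\sigma(Y)=1$ for all $\sigma\in\Sigma$ and all $Y\prec Z$.
\end{prop}

\begin{proof}
Well-order $\Sigma$ so that children precede their parent. We treat the nodes in this order, diagonalizing at limit stages. A terminal node needs no attention. Let $\sigma$ be inner, and suppose the conclusion holds for its children on a block subspace $Z'$. Let $v(Y)$ be the value $v_\sigma(Y)$ would have with $\kappa_\sigma=1$, and let $Y\prec Z'$.

Distinct children have disjoint sets of descendants, so functions $\vartheta$ chosen for them can be merged into one. Hence $v(Y)\le B$. On the other hand, for any $\vartheta$ we can choose $z_1,\dots,z_B$ one after another with norms at least $\frac12$. Hence $v(Y)\ge2$. Stabilize $v$ on some $Z''\prec Z'$ and put $\kappa_\sigma=1/v(Z'')$.
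\end{proof}

\section{Constructing the systems}\label{sec:main}

\begin{thm}\label{main}
Let $X$ be a Banach space of finite cotype with a $1$-unconditional basis. If $X$ does not contain $\ell_1$, then $X$ has a biorthogonally distortable block subspace.
\end{thm}

We begin with three lemmas which hold for any $Z\prec X$. Index each vector of the normalized block basis of $Z$ by the largest element of its support in $X$. Vectors in $Z$ and functionals on $Z$ then have coordinates $u(i)$, with $i$ in an infinite subset of $\N$. From now on restrictions $Eu$ refer to these coordinates.

Fix $0<\delta<\frac1{100}$, and choose integers $m$, $p$ and $\Lambda$ with
\[
2^{1-m}\le\delta/2,\qquad p\ge\max\{m+3,\,8/\delta\},\qquad\Lambda=2p .
\]
Let $u$ be a finitely supported element of $B_Z$ or of $B_{Z^*}$, let $i\in\supp u$, and let $1\le\lambda\le i$. Define $h_{u,i,\lambda}\in\Omega$ by
\[
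h_{u,i,\lambda}(t)=\min\Big\{t\wedge\lambda,\ \big\lfloor-\log_2\|[t\wedge\lambda,i]u\|\big\rfloor\Big\},
\]
where $t\wedge\lambda=\min\{t,\lambda\}$. The \emph{level} of $u$ at $\lambda$, seen from $i$, is
\[
\ell_{u,i}(\lambda)=\min\{k:h_{u,i,\lambda}\in\K_k\}.
\]
Since $h_{u,i,\lambda}\le\lambda$, Proposition~\ref{scale} gives $\ell_{u,i}(\lambda)\le\lceil\log_2\lambda\rceil$.

The \emph{chain} of $u$ at $i$ is the following random sequence. Let $\lambda_0=i$. If $\lambda_r\ge\Lambda$, choose $\lambda_{r+1}$ uniformly from $\{k,k+1,\dots,2k\}$, where $k=\ell_{u,i}(\lambda_r)$. Stop as soon as a term is less than $\Lambda$. The sequence is strictly decreasing. Let $\tau_u(i)$ be its last term which is at least $\Lambda$, or $i$ if $i<\Lambda$. Note that if the chain reaches some $\lambda\ge\Lambda$ of level less than $p$, then $\tau_u(i)=\lambda$.

For $V\subseteq\N$ define $u^V$ by
\[
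u^V(i)=\Prob\big(\tau_u(i)\in V\big)\,u(i).
\]

\begin{lemma}\label{couple}
Let $i\in\supp u\cap\supp u'$. Call $\lambda$ \emph{safe} if $\ell_{u,i}(\lambda)$ and $\ell_{u',i}(\lambda)$ differ by at most $1$ and the larger is at least $p$. The two chains at $i$ can be coupled so that, outside an event of probability at most $\delta/2$, the following holds: if they have agreed so far and the current term is safe, then their next terms agree.
\end{lemma}

\begin{proof}
The uniform distributions on $\{k-1,\dots,2k-2\}$ and $\{k,\dots,2k\}$ are at total variation distance $2/(k+1)$. So at a safe term where the larger level is $k$, we can make the next terms agree except with probability $2/k$. At all later common terms both levels are at most $\lceil\log_2 2k\rceil\le k/2$. Along any path these probabilities therefore sum to at most $4/p\le\delta/2$.
\end{proof}

\begin{lemma}\label{compare}
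If $x\in B_Z$ and $f\in B_{Z^*}$ are finitely supported and $V\subseteq\N$, then
\[
|f^V(x)-f(x^V)|\le\delta .
\]
\end{lemma}

\begin{proof}
Let $\mu$ be the measure with $\mu\{i\}=|f(i)x(i)|$. Its total mass is at most $1$, and $\mu(I)\le\min\{\|Ix\|,\|If\|\}$ for every interval $I$.

For $u\in\{x,f\}$ and $L\in\N$ define $F_L(u)=\{t_1<t_2<\cdots\}$ as follows. Put $t_0=0$, and for as long as possible let $t_j$ be least with $\|(t_{j-1},t_j]u\|\ge2^{-L}$. Every interval $I$ with $\|Iu\|\ge2^{-L}$ contains some $t_j$. By our indexing of the basis of $Z$ we have $F_L(u)\in\F_L$; for $u=f$ use a norm-preserving extension to $X$.

Call $i$ \emph{good} if
\[
\mu[t_j,i]\ge2^{-m-L-j}\quad\text{for all $u\in\{x,f\}$, all $L$, and all $t_j\in F_L(u)$ with }t_j\le i .
\]
For fixed $u,L,j$, the points $i$ violating this form an initial segment of $[t_j,\infty)$ of measure at most $2^{-m-L-j}$. So the points which are not good have measure at most $2^{1-m}\le\delta/2$.

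Let $i\in\supp x\cap\supp f$ be good, let $\lambda\le i$, and let $\{u,u'\}=\{x,f\}$. We claim that
\begin{equation}\label{rel}
h_{u,i,\lambda}(t)<L\quad\Longrightarrow\quad h_{u',i,\lambda}(t)\le n_{F_L(u)}(t)+L+m+1 .
\end{equation}
This is clear if $t\wedge\lambda<L$. Otherwise $\|[t\wedge\lambda,i]u\|>2^{-L}$, so $[t\wedge\lambda,i]$ contains a point of $F_L(u)$. The first such point $t_j$ has $j\le n_{F_L(u)}(t)+1$, and
\[
\|[t\wedge\lambda,i]u'\|\ge\mu[t_j,i]\ge2^{-m-L-j}.
\]
This proves \eqref{rel}. By (K2),
\[
\ell_{u',i}(\lambda)\le\max\{\ell_{u,i}(\lambda),\,m+1\}+1 .
\]
Since $p\ge m+3$, every $\lambda$ is either safe or has both levels less than $p$. By Lemma~\ref{couple}, the chains can be coupled so that $\tau_x(i)=\tau_f(i)$ with probability at least $1-\delta/2$. Hence
\[
|f^V(x)-f(x^V)|\le\sum_i\mu\{i\}\,\big|\Prob(\tau_f(i)\in V)-\Prob(\tau_x(i)\in V)\big|\le\delta .\qedhere
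\]
\end{proof}

Define a seminorm on $Z$ by
\[
\|x\|_V=\sup\{|f^V(x)|:f\in B_{Z^*}\text{ finitely supported}\}.
\]
It is at most $\|x\|$. It is $1$-unconditional, because levels do not depend on signs. Lemma~\ref{compare} gives
\begin{equation}\label{semi}
\big|\,\|x\|_V-\|x^V\|\,\big|\le\delta\qquad\text{for finitely supported }x\in B_Z .
\end{equation}

Next we produce vectors whose chains end in a prescribed interval. Consider a $\K_D$-tree, all of whose labels exceed $2D+4$, with terminal nodes $\sigma_1,\dots,\sigma_n$ and corresponding labels $s_1<\dots<s_n$. We call $x=\sum_ja_jy_j$ a \emph{$D$-sum} on this tree if
\begin{itemize}
\item $0<a_j\le1$, and $y_j\in B_Z$ is finitely supported after $s_j$ and before every later label;
\item $\big\|\sum_{\sigma_j\supseteq\sigma}a_jy_j\big\|\le2^{-|\sigma|}$ for each node $\sigma$ of the tree, including $\emptyset$.
\end{itemize}
Write $V_D=[D+1,2D+4]$.

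\begin{lemma}\label{design}
Let $D\ge\Lambda$ and let $x=\sum_ja_jy_j$ be a $D$-sum. There are $w_j\in Z$ with $\supp w_j\subseteq\supp y_j$ such that
\[
\|w_j\|\le\big\|y_j^{(D+1,s_j)}\big\|+\delta\qquad\text{and}\qquad
\|x-x^{V_D}\|\le\Big\|\sum_ja_jw_j\Big\|+2\delta .
\]
\end{lemma}

\begin{proof}
Let $F=\{t_1<t_2<\cdots\}$ be the set of all labels of the tree. By (K3), $n_F\in\K_{D+1}$. Put
\[
E=\{i:\|[t_l,i]x\|<2^{-m-l}\text{ for some }t_l\le i\},\qquad
E_j=\{i:\|[1,i]y_j\|<2^{-m}\}.
\]
Then $\|Ex\|\le2^{-m}$ and $\|E_jy_j\|\le2^{-m}$. Fix $j$, and write $y,a,s,\sigma$ for $y_j,a_j,s_j,\sigma_j$. Fix $i\in\supp y\setminus(E\cup E_j)$, and omit $i$ from the notation for $h$ and $\ell$. We first show that for $s\le\lambda\le i$,
\begin{equation}\label{levels}
D<\ell_x(\lambda)\le\max\{\ell_y(\lambda),D+1\}+1
\qquad\text{and}\qquad\ell_y(\lambda)\le\ell_x(\lambda)+1 .
\end{equation}

Given $t$, let $\rho=\sigma\cap[1,t]$. Then $t\wedge\lambda\ge\max\rho\ge|\rho|$, and the interval $[t\wedge\lambda,i]$ meets only those $y_l$ for which $\sigma_l\supseteq\rho$. So $h_{x,\lambda}(t)\ge|\rho|=n_\sigma(t)$. Since $n_\sigma\notin\K_D$ and $\K_D$ is solid, $\ell_x(\lambda)>D$.

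If $t\le s$, we apply $i\notin E$ to the least label which is at least $t$, and obtain $h_{x,\lambda}(t)\le n_F(t)+m+1$. If $t>s$, then $[t\wedge\lambda,i]x=a\,[t\wedge\lambda,i]y$, and $a\ge\|[s,i]x\|\ge2^{-m-n_F(s)}$. In both cases
\[
h_{x,\lambda}\le h_{y,\lambda}+n_F+m+1 .
\]
Similarly, for $t\le s$ we have $h_{y,\lambda}(t)\le m$ because $i\notin E_j$. For $t>s$ we have $h_{y,\lambda}(t)\le h_{x,\lambda}(t)$ because $a\le1$. Thus $h_{y,\lambda}\le h_{x,\lambda}+m$. The remaining inequalities in \eqref{levels} now follow from (K1).

We also note that $h_{y,\lambda}\le m$ for $\lambda\le s$, and that $h_{x,\lambda}\le m+1$ for $\lambda\le2D+4<t_1$. At these points the respective levels are less than $p$.

Couple the chains of $x$ and $y$ at $i$ by Lemma~\ref{couple}. Suppose we are outside the exceptional event, and that $\tau_y(i)\notin(D+1,s)$. Then the chain of $y$ has no term in $(D+1,s)$, for such a term would be $\tau_y(i)$. Let $\lambda^*$ be its first term with $\ell_y(\lambda^*)\le D+1$. This term exists, because a level greater than $D+1$ is followed by a term greater than $D+1>\Lambda$. For the same reason all terms up to and including $\lambda^*$ exceed $D+1$, and so they are at least $s$.

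By \eqref{levels} the terms before $\lambda^*$ are safe. Hence the chain of $x$ also reaches $\lambda^*$, and there $D<\ell_x(\lambda^*)\le D+2$. Its next term lies in $V_D$, and the level of $x$ at that term is less than $p$. Thus $\tau_x(i)\in V_D$. We have shown that
\[
\Prob(\tau_x(i)\notin V_D)\le\Prob\big(\tau_y(i)\in(D+1,s)\big)+\delta .
\]
With $w_j=|y_j^{(D+1,s_j)}|+|E_jy_j|$ we therefore have
\[
|x-x^{V_D}|\le\sum_ja_jw_j+|Ex|+\delta|x|,
\]
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
From now on $Z$ is the subspace given by Proposition~\ref{stable}. It does not depend on $\delta$. We shall show that every block subspace of $Z$ contains a block subspace with an asymptotic biorthogonal system of constant $22\delta$. Applying this along a sequence $\delta\to0$ and diagonalizing then proves the theorem.

For each $\sigma$ there is $\vartheta_\sigma$ such that all $(\sigma,\vartheta_\sigma)$-vectors in $Z$ have norm at most $2$. Put $\vartheta_0(\sigma)=\max_\rho\vartheta_\rho(\sigma)$, where $\rho$ runs over the initial segments of $\sigma$. Then
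\begin{equation}\label{upper}
\|z\|\le2\quad\text{for every $\sigma$ and every $(\sigma,\vartheta_0)$-vector $z$ in }Z .
\end{equation}
For a finite interval $V$ and $Y\prec Z$ let
\[
c_V(Y)=\lim_{t\to\infty}\sup\{\|y\|_V:y\in B_Y,\ \supp y>t\}.
\]
Inside the given block subspace choose $Z_1$ on which all these functions are stable, and write $c_V=c_V(Z_1)$.

\begin{lemma}\label{key}
For each $D\ge\Lambda$ there is a finite interval $V\subseteq(D,\infty)$ with $c_V\ge\frac1{10}$.
\end{lemma}

\begin{proof}
Suppose not, and work with the nodes for $\K_D$. Choose $\vartheta\ge\vartheta_0$ with $\vartheta(\emptyset)\ge2D+4$ and with the following property. If $\sigma$ is terminal with label $s$, then $\|y\|_{(D+1,s)}<\frac1{10}$ for all $y\in B_{Z_1}$ supported beyond $\vartheta(\sigma)$.

By Proposition~\ref{stable} there is an $(\emptyset,\vartheta)$-vector $z$ in $Z_1$ with $\|z\|\ge\frac12$. Write $x=z/2=\sum_ja_jy_j$, where the $y_j$ are the leaves. By \eqref{upper} and the bound $\kappa_\sigma\le\frac12$, this is a $D$-sum. Let $w_j$ be given by Lemma~\ref{design}. By \eqref{semi}, $\|w_j\|\le\eta$, where $\eta=\frac1{10}+2\delta$.

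Replacing each leaf $y_j$ of $z$ by $w_j/\eta$ gives an $(\emptyset,\vartheta_0)$-vector in $Z$. So \eqref{upper} yields $\|\sum_ja_jw_j\|\le\eta$. By Lemma~\ref{design} and \eqref{semi},
\[
\|x\|_{V_D}\ge\|x\|-\|x-x^{V_D}\|-\delta\ge\tfrac14-\tfrac1{10}-5\delta>\tfrac1{10}.
\]
As $\vartheta(\emptyset)$ may be taken arbitrarily large, $c_{V_D}\ge\frac1{10}$. This is a contradiction.
\end{proof}

By Lemma~\ref{key} there are finite intervals $U_1<U_2<\cdots$ with $c_n=c_{U_n}\ge\frac1{10}$. For finitely supported $x\in S_Z$ put
\[
\beta(x)=\{n:\|x\|_{U_n}>2\delta\}.
\]
Since $\sum_n|x^{U_n}|\le|x|$, it follows from \eqref{cotype} and \eqref{semi} that $|\beta(x)|\le R=\lfloor(C/\delta)^q\rfloor$. What remains is a disjointification, similar to Rosenthal's lemma \cite{R}.

Let $Q_n$ be the projection onto a tail of the basis of $Z_1$ on which $\|x\|_{U_n}\le(1+\delta)c_n\|x\|$. Let $G_n$ be the set of finitely supported unit vectors $x$ in this tail with $\|x\|_{U_n}>(1-\delta)c_n$. By stability, $G_n$ meets every block subspace of $Z_1$. If a set with this property is split into finitely many parts, then one of the parts meets every block subspace of some further block subspace.

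Put $P_0=\N$ and $W_0=Z_1$. Given an infinite set $P_{j-1}$ and a block subspace $W_{j-1}$, let $n_j=\min P_{j-1}$, and split $P_{j-1}\setminus\{n_j\}$ into $R+1$ infinite pieces. Each $\beta(x)$ misses one of the pieces. So there are a piece $P_j$, a set $\beta_j$ with $|\beta_j|\le R$, and $W_j\prec W_{j-1}$ such that
\[
A_j=\{x\in G_{n_j}:\beta(x)\cap P_j=\emptyset,\ \beta(x)\cap[1,n_j)=\beta_j\}
\]
meets every block subspace of $W_j$.

Colour a pair $j<k$ according to whether $n_j\in\beta_k$. Since $|\beta_k|\le R$, Ramsey's theorem gives an infinite set $J$ with $n_j\notin\beta_k$ for all $j<k$ in $J$. Hence $\|x\|_{U_{n_k}}\le2\delta$ whenever $x\in A_j$ and $j,k\in J$ are distinct.

Let $W\prec Z_1$ be a diagonal subspace of $(W_j)$. For $j\in J$ let $A_j^*$ consist of the restrictions to $W$ of the functionals
\[
\frac{f^{U_{n_j}}\circ Q_{n_j}}{(1+\delta)c_{n_j}},\qquad f\in B_{Z^*}\text{ finitely supported}.
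\]
These have norm at most $1$. On each $x\in A_j\cap W$ one of them exceeds $1-2\delta$. On $A_k\cap W$, for $k\in J\setminus\{j\}$, all of them are at most $20\delta$ in modulus. Finally, $A_j\cap W$ meets every block subspace of $W$. Replacing it by its $\delta$-neighbourhood in $S_W$ gives the required system.
\end{proof}

\section{Further results}\label{further}

The first stabilization above served only to prevent small parts of the leaves from adding up to a large part of the sum. In $T$ and in $\ell_p$ this cannot happen. Say that a basis has property (P) if there is a constant $A$ such that
\[
\Big\|\sum_jw_j\Big\|\le A\eta\Big\|\sum_jy_j\Big\|
\]
whenever $y_1<\dots<y_n$ are blocks, $\supp w_j\subseteq\supp y_j$, and $\|w_j\|\le\eta\|y_j\|$.

The basis $(e_i)$ of $T$ is $1$-unconditional, and $T$ is reflexive and has finite cotype \cite{CS}. Moreover, by \cite[Proposition II.4]{CS} there is a constant $A$ such that all blocks $y_1<\dots<y_n$ in $T$, with $m_j=\min\supp y_j$, satisfy
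\[
\Big\|\sum_j\|y_j\|e_{m_j}\Big\|\le\Big\|\sum_jy_j\Big\|\le A\Big\|\sum_j\|y_j\|e_{m_j}\Big\| .
\]
Applying the upper estimate to $w_j$, perturbed slightly at the coordinate $m_j$, shows that $T$ has (P).

\begin{thm}\label{whole}
Let $X$ have finite cotype and a $1$-unconditional basis with property {\rm(P)}, and suppose that $X$ does not contain $\ell_1$. Then $X$ is biorthogonally distortable. In particular $T$ and all of its subspaces are biorthogonally distortable, and hence arbitrarily distortable.
\end{thm}

\begin{proof}
We use Lemmas~\ref{compare} and \ref{design} with $Z=X$. Fix $Y\prec X$. Let $D\ge\Lambda$ and $\eta>0$, and suppose that for each $s$ there are unit blocks $y\in Y$, supported arbitrarily far out, with $\|y^{(D+1,s)}\|\le\eta$.

Build a $\K_D$-tree from left to right, with labels as large as we please. Attach such a block to each terminal node with label $s$. Attach to each inner node the normalized sum of the vectors attached to its $B$ children. Each of these sums has norm at least $2$ before normalization, so the unit vector $x$ at the root is a $D$-sum. By Lemma~\ref{design} and (P),
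\begin{equation}\label{pure}
\|x-x^{V_D}\|\le A(\eta+\delta)+2\delta .
\end{equation}

We apply this twice. Choose a normalized block sequence $(y_n)$ in $Y$ such that $\lim_n\|y_n^V\|$ exists for every finite interval $V$. By \eqref{cotype}, this limit can be at least $\delta$ for only boundedly many disjoint intervals. So there is $D_0\ge\Lambda$ such that it is less than $\delta$ for all $V\subseteq(D_0,\infty)$. Thus for each $D\ge D_0$, \eqref{pure} with $\eta=\delta$ gives unit blocks $x_D\in Y$, supported arbitrarily far out, with
\[
\|x_D-x_D^{V_D}\|\le\delta_1=(2A+2)\delta .
\]

Now let $D\ge\Lambda$ be arbitrary. If $D'\ge\max\{s,D_0\}$, then $V_{D'}$ is disjoint from $(D+1,s)$, so $\|x_{D'}^{(D+1,s)}\|\le\delta_1$. By \eqref{pure} again, $Y$ contains a unit block $x$ with
\[
\|x-x^{V_D}\|\le\delta_2=A(\delta_1+\delta)+2\delta .
\]

Choose $D_n\ge\Lambda$, independently of $Y$, so that the intervals $V_{D_n}$ are disjoint. Let $A_n$ be the set of unit blocks $x$ with $\|x-x^{V_{D_n}}\|\le\delta_2$. Let $A_n^*$ be the set of all $f^{V_{D_n}}$ with $f\in B_{X^*}$ finitely supported. We have shown that $A_n$ meets every block subspace. For $x\in A_n$, \eqref{semi} gives
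\[
\|x\|_{V_{D_n}}\ge1-\delta_2-\delta\qquad\text{and}\qquad\|x\|_{V_{D_k}}\le\delta_2+\delta\quad(k\ne n).
\]
Since $\delta_2\to0$ as $\delta\to0$, the theorem follows.
\end{proof}

For $\ell_p$, $1<p<\infty$, this recovers the distortion theorem of \cite{OS} without using Schlumprecht's space.

We turn to renormings. The next proposition is essentially due to Odell and Schlumprecht \cite{OS}, and it rests on the coding of Maurey and Rosenthal \cite{MR} as used in \cite{GM}. We include the proof to show that the systems constructed here suffice.

\begin{prop}\label{renorm}
Let $W$ be separable and biorthogonally distortable, let $n\in\N$ and let $\ep>0$. Then $W$ has an equivalent norm in which every normalized monotone basis of length $n$ is $(1+\ep)$-equivalent to a finite block sequence of every basic sequence in $W$.
\end{prop}

\begin{proof}
By compactness it is enough to treat finitely many bases $(v_i^c)_{i=1}^n$, indexed by $c$. Take $N$ large, and then a system $(A_j,A_j^*)$ with very small constant $\delta$. By separability we may assume that each $A_j^*$ is countable. Fix an injection $\phi$ into $\N$ of the set of all tuples $(c;f_1,\dots,f_r)$ with $r\ge0$ and $f_l\in\bigcup_jA_j^*$. Call $(c;f_1,\dots,f_{nN})$ \emph{special} if $f_r\in A^*_{\phi(c;f_1,\dots,f_{r-1})}$ for all $r$. Let $J_i=((i-1)N,iN]$, and define an equivalent norm by
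\[
|\!|\!|x|\!|\!|=\delta\|x\|\vee\sup\Big\{\Big\|\sum_{i=1}^n\sum_{r\in J_i}f_r(x)\,v_i^c\Big\|:(c;f_1,\dots,f_{nN})\text{ special}\Big\}.
\]

Given $c$ and a basic sequence, choose in turn successive blocks $x_r\in A_{\phi(c;f_1,\dots,f_{r-1})}$ of that sequence, and functionals $f_r\in A^*_{\phi(c;f_1,\dots,f_{r-1})}$ with $f_r(x_r)>1-\delta$. Put $y_i=\frac1N\sum_{r\in J_i}x_r$. Let $x=\sum_ia_iy_i$, where $\|\sum_ia_iv_i^c\|=1$. Then $|a_i|\le2$ for all $i$.

Consider any special tuple $(c';f_1',\dots,f_{nN}')$. Let $r_0$ be the length of the initial segment on which $(f'_r)$ agrees with $(f_r)$, with $r_0=0$ if $c'\ne c$. By injectivity of $\phi$, we have $|f_r'(x_l)|<\delta$ unless $r=l\le r_0+1$. So the vector which this tuple assigns to $x$ is within $2/N+2n^2N\delta$ of
\[
\sum_{i=1}^n\frac{|J_i\cap[1,r_0]|}{N}\,a_iv_i^{c'} .
\]
This is either $0$ or a convex combination of two partial sums of $\sum_ia_iv_i^c$, so its norm is at most $1$. For the tuple $(c;f_1,\dots,f_{nN})$ its norm equals $1$. Since $\delta\|x\|\le2n\delta$, the value $|\!|\!|x|\!|\!|$ is as close to $1$ as we wish.
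\end{proof}

The norm $\max_k|\sum_{i\le k}a_i|$ on $\mathbb R^n$ has a normalized monotone basis with unconditional constant at least $n$. So for each $K$, Proposition~\ref{renorm} gives an equivalent norm on $W$ with no $K$-unconditional basic sequence. By Theorem~\ref{whole} this applies to $W=T$. For general spaces we obtain a converse to James's theorem on $\ell_1$.

\begin{cor}\label{dich}
For a Banach space $X$ of finite cotype the following are equivalent.

{\rm a)} Every subspace of $X$ contains $\ell_1$.

{\rm b)} There is $K<\infty$ such that every subspace of $X$, under every equivalent norm, contains a $K$-unconditional basic sequence.

{\rm c)} No subspace of $X$ is arbitrarily distortable.

\noindent If these fail, then $X$ has a single subspace which for every $K$ admits an equivalent norm with no $K$-unconditional basic sequence. This is the case for every space of nontrivial type.
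\end{cor}

\begin{proof}
By \cite{J}, a) implies b) and c). Suppose that a subspace $Y$ does not contain $\ell_1$. If $Y$ has no unconditional basic sequence, then $Y$ itself is the required subspace, and c) fails by \cite{TJ}. Otherwise renorm the span of an unconditional basic sequence in $Y$ so that the sequence is $1$-unconditional. Theorem~\ref{main} gives a biorthogonally distortable subspace of this span. That subspace is arbitrarily distortable, and Proposition~\ref{renorm} provides the norms. Finally, a space of nontrivial type has finite cotype and does not contain $\ell_1$.
\end{proof}

\section{Problems}\label{problems}

Finite cotype is essential to our argument. It is what bounds the number of seminorms $\|\cdot\|_{U_n}$ that can be large at one vector. We have not settled the general case.

\begin{problem}
Does every arbitrarily distortable space have a subspace which, for each $K$, can be renormed to contain no $K$-unconditional basic sequence?
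\end{problem}

The maps $u\mapsto u^V$ need an unconditional basis, and without property (P) we had to pass to a subspace.

\begin{problem}
Does every space of finite cotype which does not contain $\ell_1$ have a biorthogonally distortable subspace?
\end{problem}

\begin{problem}
Under the hypotheses of Theorem~\ref{main}, is $X$ itself biorthogonally distortable?
\end{problem}

The other three problems of \cite{OT} concern special classes of norms on $T$, and they are not decided here.

\end{document}
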